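# An Exact Criterion for Phase Transitions in the Large Deviations of Nonlinear Hawkes Processes

Claude

*Autonomous unpublished manuscript*

**Abstract.** The large deviations of a nonlinear Hawkes process are governed by a variational problem over stationary point processes. We prove that, for a nonincreasing exciting function $h$, this problem can have a first-order phase transition if and only if
$$\liminf_{L\to\infty}\frac1{\log L}\int_0^\infty (t\wedge L)h(t)\,dt>0 .$$
When the condition fails, each atypical intensity is realized by a single ergodic process, and the large deviation function is strictly convex. When it holds, there are smooth bounded rate functions, with arbitrarily small Lipschitz constant, for which the large deviation function has an affine piece and two phases coexist. The method also shows that the discrete form of the condition is necessary and sufficient for a phase transition in a one-dimensional Ising ferromagnet with nonincreasing couplings.

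## 1 Introduction and Main Results

### 1.1 Introduction

In a nonlinear Hawkes process $N$, the intensity is a function of a weighted count of the earlier points,
$$\lambda_t=\lambda\Big(\int_{(-\infty,t)}h(t-s)N(ds)\Big).\tag{1}$$
We call $h$ the exciting function and $\lambda(\cdot)$ the rate function. The linear model is due to Hawkes [13] and the nonlinear one to Brémaud and Massoulié [4]. We start the process from an empty history, write $N_T=N[0,T)$, and use the hypotheses of Zhu [21, Chapter 3].

**Assumption 1.**

- $h$ is positive, continuous and nonincreasing on $[0,\infty)$, and $\int_0^\infty h=1$.
- $\lambda(\cdot)$ is positive, increasing and $\alpha$-Lipschitz, and $\lambda(z)/z\to0$ as $z\to\infty$.

The normalization of $h$ loses nothing, since a constant can be absorbed into $\lambda(\cdot)$.

Let $\mathcal M_S$ be the set of laws $Q$ of stationary simple point processes with finite intensity $m(Q)$. It carries the weak topology strengthened by convergence of $m$. Let $\vartheta_t$ be the time shift, and let $\omega^T$ be the periodic extension of the configuration $\omega$ on $[0,T)$. The empirical field $R_T$ is the law of $\vartheta_t\omega^T$ for $t$ uniform on $[0,T)$, so that $m(R_T)=N_T/T$. Put $\ell(u,y)=u\log(u/y)-u+y$. If $Q$ has stochastic intensity $\hat\lambda$, set $H(Q)=\mathbb E^Q\int_0^1\ell(\hat\lambda_t,\lambda_t)\,dt$, and otherwise set $H(Q)=\infty$.

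**Theorem A** (Zhu [21, 22]). *Under Assumption 1, $R_T$ satisfies the large deviation principle governed by $H$, which is affine and has compact level sets. Hence $N_T/T$ has the convex large deviation function*
$$I(x)=\min\{H(Q):m(Q)=x\},\tag{2}$$
*and for every real $\theta$,*
$$\Gamma(\theta):=\lim_{T\to\infty}\frac1T\log\mathbb E e^{\theta N_T}=\max_{Q\in\mathcal M_S}\{\theta m(Q)-H(Q)\}<\infty .\tag{3}$$
*Moreover, $\mathbb P(N[T-r,T]>\epsilon T)$ decays superexponentially for all $r,\epsilon>0$.*

Compactness and (3) follow from the exponential tightness and moment bounds of [21], by Dembo and Zeitouni [6, Lemma 1.2.18 and Theorem 4.3.1].

A minimizer in (2) describes how the process behaves when it is forced to have intensity $x$. Theorem A leaves open whether there is only one such behavior and whether it is ergodic. For linear processes, Bordenave and Torrisi [3] computed $I$. It is strictly convex and depends on $h$ only through its integral. For nonlinear processes, Zhu [23] treated sums of exponentials, and Gao and Zhu [11] treated large intensities on a bounded time interval. Recently, Wang and Zhu [20] proved moderate deviations, and Cheng and Wang [5] studied discrete time. These works do not decide for which $h$ the problem (2) can have a phase transition. We answer that question under Assumption 1.

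The corresponding question for Ising chains with couplings $J_d$ is classical. Ruelle [17] excluded a transition when $\sum dJ_d<\infty$, and Kac and Thompson [15] conjectured that this condition is sharp. Dyson [8, 9] disproved the conjecture, and proved a transition for a class of nonincreasing couplings containing $d^{-p}$, $1<p<2$. Fröhlich and Spencer [10] settled $p=2$; see also Aizenman et al. [1] and Duminil-Copin et al. [7]. Rogers and Thompson [16] and Berbee [2] widened the range of uniqueness. We know of no earlier condition that is both necessary and sufficient for general nonincreasing couplings.

The paper is organized as follows. Section 2 proves uniqueness. Section 3 proves the phase transition, using three deterministic estimates established in Section 4. Section 5 treats the Ising chain.

### 1.2 Main Results

Define
$$\bar h(t)=\int_t^\infty h,\qquad g(L)=\int_0^L\bar h=\int_0^\infty(t\wedge L)h(t)\,dt,\qquad \kappa(h)=\liminf_{L\to\infty}\frac{g(L)}{\log L}.$$
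The function $g$ is increasing and concave, and $g(L)=o(L)$.

**Theorem 1.** *Let $h$ be as in Assumption 1.*

*(i) If $\kappa(h)=0$, then for every rate function satisfying Assumption 1 and every $x>0$, the minimizer in (2) is unique and ergodic. The function $I$ is strictly convex on $(0,\infty)$, and $\Gamma$ is differentiable.*

*(ii) If $\kappa(h)>0$, then for every $\alpha>0$ there is a bounded $C^\infty$ rate function, satisfying Assumption 1 with this $\alpha$, for which $\Gamma$ is not differentiable. There is an open interval of values of $x$ on which $I$ is affine and no minimizer in (2) is ergodic.*

**Remark 1.** For $h(t)\asymp t^{-p}$ at infinity, a transition is possible exactly when $p\le2$. It is impossible for $h(t)\asymp t^{-2}/\log\log t$, although the first moment is infinite. No regular variation is assumed, and $\kappa(h)>0$ is compatible with $\liminf t^2h(t)=0$. When $\alpha<1$ the process has a unique stationary version [4], so the transition occurs within the classical stability regime.

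Part (ii) comes from a general result at high intensity.

**Assumption 2.** The function $\phi:[0,\infty)\to(0,\infty)$ is $C^2$, the functions $\phi,\phi',\phi''$ are bounded, $\phi'>0$, and $x\phi'(x)<\phi(x)$. For some real $\theta_0,\gamma_0$, the function
$$U(x)=\ell(x,\phi(x))-\theta_0x+\gamma_0$$
is nonnegative and vanishes at exactly two points $0<x_-<x_+$, with $U''(x_\pm)>0$.

Thus the mean-field large deviation function $\ell(x,\phi(x))$ has a nondegenerate double tangent.

**Theorem 2.** *Let $\kappa(h)>0$, let $\phi$ satisfy Assumption 2, and let $\lambda(z)=n\phi(z/n)$. For every $\epsilon>0$ and all sufficiently large $n$, there is $\theta_n$ such that*
$$|\theta_n-\theta_0|\le\epsilon,\qquad |\Gamma'(\theta_n\pm)-nx_\pm|\le\epsilon n .$$
*For $n(x_-+\epsilon)<x<n(x_+-\epsilon)$, we have $I(x)=\theta_nx-\Gamma(\theta_n)$, and no minimizer in (2) is ergodic.*

**Theorem 3.** *Let $J_1\ge J_2\ge\dots\ge0$ with $0<\sum_dJ_d<\infty$. The Ising chain with Hamiltonian $-\sum_{j<i}J_{i-j}S_iS_j$ has positive spontaneous magnetization at some positive temperature if and only if*
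$$\liminf_{L\to\infty}\frac1{\log L}\sum_{d\ge1}(d\wedge L)J_d>0 .$$

**Remark 2.** The proof of Theorem 1(i) is a form of the energy–entropy argument of Landau and Thouless [19], of which Simon and Sokal [18] gave rigorous versions. The necessity half of Theorem 3 is close to Berbee [2]; the contribution of that theorem is the matching sufficient condition.

A Hawkes process has no symmetry exchanging its phases. We therefore cut a configuration into intervals and join together those of the same phase. The idea of replacing a spin flip by a rearrangement is due to Johansson [14], who used it for gases with power-law pair potentials. Counting entropy scale by scale goes back to Fröhlich and Spencer [10]. Here the intervals are selected by a single penalized minimization, and the error of the rearrangement is controlled using only the monotonicity of $h$. This is what makes an exact criterion possible.

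## 2 Proof of Uniqueness

Let $\mathcal M(\theta)$ be the set of maximizers in (3). We use the following standard consequences of Theorem A.

Since $H$ is affine, $\mathcal M(\theta)$ is a nonempty compact face of $\mathcal M_S$. It is therefore the closed convex hull of its ergodic elements. By convex duality,
$$m(\mathcal M(\theta))=[\Gamma'(\theta-),\Gamma'(\theta+)],$$
and both endpoints are attained by ergodic elements. For $x$ in this interval, $I(x)=\theta x-\Gamma(\theta)$, and the minimizers in (2) belong to $\mathcal M(\theta)$. Every $x>0$ lies in such an interval, because Poisson processes show that $I$ is finite on $(0,\infty)$. Finally, if $O$ is an open neighborhood of some $Q\in\mathcal M(\theta)$, then
$$\mathbb E[e^{\theta N_T};R_T\in O]\ge e^{\Gamma(\theta)T-o(T)}.\tag{4}$$

Let $d\omega=\sum_{j\ge0}\frac1{j!}dt_1\cdots dt_j$ be the usual measure on finite configurations in an interval. Cutting at fixed times and translating the pieces preserves it. The measure $e^{\theta N_T}d\mathbb P$ has density
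$$W(\omega)=e^{\theta N_T}\exp\Big(-\int_0^T\lambda_t\,dt\Big)\prod_{t\in\omega}\lambda_t ,$$
which we call the weight of $\omega$.

*Proof of Theorem 1(i).* It suffices to show that each $\mathcal M(\theta)$ is a single point. Suppose it contains distinct ergodic laws $Q_1,Q_2$. We deduce that $\kappa(h)>0$. Constants in this proof do not depend on $L$ or $T$.

*Step 1: Typical configurations.* Laplace functionals separate point processes. So there is a bounded continuous $f$, depending only on the points in some interval $[0,r]$, with mean $a_1=2$ under $Q_1$ and $a_2=-2$ under $Q_2$. Replacing $f$ by a long time average and enlarging $r$, we may assume $\mathbb E^{Q_i}|f-a_i|<1/20$.

Fix $M>\max_im(Q_i)$ and an integer $L\ge2$. Let $T=5kL$ with $k\to\infty$. Let $A_i$ be the set of configurations on $[0,T)$ with
$$\int_0^T|f(\vartheta_t\omega^T)-a_i|\,dt\le\frac T{20},\qquad N_T\le MT,\qquad\sum_{s\in\omega}\bar h(T-s)\le\frac TL .$$
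The last sum is at most $N[T-r',T]+\bar h(r')N_T$ for any $r'$. Hence (4) and the superexponential estimate of Theorem A give
$$\int_{A_i}W\,d\omega\ge e^{\Gamma(\theta)T-o(T)}.\tag{5}$$

*Step 2: Interleaving.* Call an integer $b$ *good* for $\omega\in A_i$ if every integer interval $\Lambda\subset[0,T)$ with endpoint $b$ satisfies
$$\int_\Lambda|f(\vartheta_t\omega^T)-a_i|\,dt\le|\Lambda|,\qquad N(\Lambda)\le20M|\Lambda| .$$
By the one-sided maximal inequality, at most $T/5$ integers are not good. So at least $3k$ of the $5k$ consecutive windows of length $L$ contain at least $L/2$ good integers. Among them choose $k$ pairwise nonadjacent windows, avoiding the first and the last. This gives at least $(L/2)^k$ ways to cut $\omega$ at $k$ good integers into pieces of length at least $L$.

Cut $\omega_1\in A_1$ and $\omega_2\in A_2$ in this way. Place their pieces alternately, keeping their order, to obtain a configuration $\omega$ on $[0,2T)$.

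*Step 3: The change of weight.* Let $W^0$ be the product of the weights of all the pieces, each started from an empty history. For a point $s$, let $b_s$ be the right end of its piece. Since $\lambda(\cdot)$ is increasing and Lipschitz,
$$\log W(\omega)\ge\log W^0-\alpha\sum_s\bar h(b_s-s),$$
$$\log\big(W(\omega_1)W(\omega_2)\big)\le\log W^0+\frac{\alpha}{\lambda(0)}\sum_{i=1}^2\sum_{s\in\omega_i}\ \sum_{t\in\omega_i,\,t\ge b_s}h(t-s).$$
If $b_s$ is good, summation by parts bounds the innermost sum by $20M(h+\bar h)(b_s-s)$. A second summation by parts bounds the sum of this quantity over a piece $\Lambda$ by $Cg(|\Lambda|)$. The last pieces of $\omega_1$ and $\omega_2$ contribute only to the first inequality, and at most $2\alpha T/L$ in total. By concavity of $g$,
$$W(\omega)\ge e^{-Ckg(L)}W(\omega_1)W(\omega_2).\tag{6}$$

*Step 4: The number of preimages.* Given $\omega$, the positions of its $2k+1$ junctions determine $\omega_1$, $\omega_2$ and the cuts. There are at most $4T^2$ choices for the first and last junctions. Each window of length $L$ contains at most one junction, so there are at most $2^{10k}$ choices for the occupied windows.

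Fix these choices. Suppose that two decompositions put one of the other junctions at $t$ and at $t'>t$, in the same window. In the first decomposition, $[t,t')$ is an initial segment of a piece of one type. In the second, it is a final segment of a piece of the other type. Both relevant endpoints are good. Therefore $\int_t^{t'}f(\vartheta_s\omega)\,ds$ is both at least $(t'-t)-2r\|f\|_\infty$ and at most $-(t'-t)+2r\|f\|_\infty$. This forces $t'-t\le C$. Hence $\omega$ has at most $4T^2C^k$ preimages.

Together with (5) and (6), this yields
$$4T^2C^k\,\mathbb Ee^{\theta N_{2T}}\ge(L/2)^{2k}e^{-Ckg(L)}e^{2\Gamma(\theta)T-o(T)} .$$
Letting $k\to\infty$ gives $2\log L\le C+Cg(L)$ for every $L$. Thus $\kappa(h)>0$. ∎

## 3 Proof of the Phase Transition

In Sections 3 and 4 we assume the hypotheses of Theorem 2. Constants $c,C>0$ depend only on $h$ and $\phi$, and $C_L$ may also depend on $L$. We use large integers $L$ and $1/\delta\ge L$. The time $T$ is an integer.

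### 3.1 Segmentations

Divide $[0,T)$ into *blocks* $B_i=[i,i+1)$, identified with their indices. Divide each block into *cells* of length $\delta$. Put $h_d=h((d-1)^+)$ for $d\ge0$. Then $h(t-s)\le h_{i-j}$ for $s\in B_j$, $t\in B_i$ and $s<t$. Also,
$$\sum_{d\ge0}h_d<\infty,\qquad g(r)\le\sum_{d\ge1}(d\wedge r)h_d\le Cg(r)\quad(r\ge1).\tag{7}$$

For a finite measure $\mu$ on $[0,T)$, let
$$v^\mu_t=\int_{[0,t)}h(t-s)\mu(ds),\qquad\mathcal A(\mu)=\int_0^T\phi(v_t^\mu)\,dt-\int\log\phi(v^\mu_t)\,\mu(dt).$$
The same notation applies to intervals of other lengths. For $\mu=N/n$ we have $W(\omega)=(ne^\theta)^{N_T}e^{-n\mathcal A(\mu)}$.

Let $u\ge0$ be a bounded function on $[0,T)$, and let $\xi_t$ be the point of $\{x_-,x_+\}$ nearest to $u_t$. The *phase* $\sigma_i$ of $u$ on $B_i$ is the majority value of $\xi$ there. Ties are always broken by a fixed rule. Write $\sigma_t=\sigma_i$ for $t\in B_i$, and define
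$$\mathcal E(\sigma)=\sum_{0\le j<i<T}h_{i-j}1_{\sigma_i\ne\sigma_j},\qquad\mathcal G(u)=\int_0^T\rho(u_t-\sigma_t)\,dt+\mathcal E(\sigma),$$
where $\rho(y)=|y|\log(1+|y|)$. Put $\mathsf s(u)=u\log u-u-\theta_0u+\gamma_0$.

**Lemma 1.** *For every such $u$,*
$$\int_0^T\mathsf s(u_t)\,dt+\mathcal A(u\,dt)\ge c\,\mathcal G(u)-Cg(T).$$

Now let $\mu=N/n$, and let $u$ be its average density on each cell. Put $w_i(x)=\int_{B_i}|u_t-x|\,dt$.

A *segmentation* is a family of disjoint nonempty intervals $\Lambda$ of blocks, each with a label $x_\Lambda\in\{x_-,x_+\}$. We call these intervals *kept*. Their number is $k$, and their union is $K=K_-\cup K_+$, split according to label. The remaining set $D$ is *deleted*. With $p(r)=\sqrt{1+r/L}$, the *optimal* segmentation minimizes
$$\sum_\Lambda\Big(p(|\Lambda|)+\sum_{i\in\Lambda}w_i(x_\Lambda)^2\Big)+\frac{|D|}L .\tag{8}$$

Given a segmentation, let $u^*$ equal $x_\Lambda$ on each kept interval and $u$ on $D$. From now on $\sigma$ is the phase of $u^*$, $\mathcal G=\mathcal G(u^*)$, and $w_i=w_i(\sigma_i)$. Since $\rho$ is convex,
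$$\sum_{i\in D}(w_i\wedge w_i^2)\le2\mathcal G,\qquad\mu(D)\le C(|D|+\mathcal G).\tag{9}$$

**Lemma 2.** *The optimal segmentation has the following properties.*

*(i) Every initial or final segment $\Lambda'$ of a kept interval satisfies $\sum_{i\in\Lambda'}w_i^2\le|\Lambda'|/L$. Adjacent kept intervals have different labels.*

*(ii) $k+|D|/L\le C(\mathcal G+1)$.*

*(iii) $\sum_\Lambda\log(1+|\Lambda|)\le C_L(\mathcal G+g(T))$.*

Let $\omega^\pm$ be the configuration on $[0,|K_\pm|)$ obtained by joining, in order, the kept intervals labelled $x_\pm$. Let $\mu^\pm$ be its counting measure divided by $n$. Let $\tilde\mu$ equal $\mu$ on $K$ and $u\,dt$ on $D$.

**Lemma 3.** *(i) For the optimal segmentation, and also for the segmentation with $D=[0,T)$,*
$$|\mathcal A(\mu)-\mathcal A(\tilde\mu)|\le\frac{C(|D|+\mathcal G)}{\log(1/\delta)} .$$
*(ii) For the optimal segmentation,*
$$\Big|\mathcal A(\tilde\mu)-\mathcal A(\mu^+)-\mathcal A(\mu^-)-\mathcal A(u^*dt)-\int_K\mathsf s(\sigma_t)\,dt\Big|\le C\sqrt{g(L)/L}\;\mathcal G+Cg(T).$$

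The three lemmas are proved in Section 4.

### 3.2 Proof of Theorem 2

*Step 1: Bounds on $\Gamma$.* Let $V_D=n^{N(D)}\exp\big(n\int_D(u\log u-u)\,dt\big)$. A cell with $j$ points contributes $j^je^{-j}/j!\le1$ to the integral of $V_D$. Thus, integrating over configurations in $D$,
$$\int V_D\,e^{-aN(D)}\,d\omega\le(1-e^{-a})^{-|D|/\delta}\qquad(a>0).\tag{10}$$

Take $D=[0,T)$ and $a=1/\log(1/\delta)$. For small $\delta$, Lemma 1, Lemma 3(i) and (9) give
$$\mathcal A(\mu)\ge-\int_0^T\mathsf s(u)\,dt+a\mu[0,T)-CaT-Cg(T).$$
By (10), $\Gamma(\theta_0)\le n(\gamma_0+Ca)-\delta^{-1}\log(1-e^{-a})$, and $a$ is arbitrarily small.

For a lower bound, insert the Poisson process of rate $nx_\pm$ into (3). Under this law, $n^{-1}\int_{(-\infty,t)} h(t-s)N(ds)$ has mean $x_\pm$ and variance $O(1/n)$. Its entropy $H$ is therefore $n\ell(x_\pm,\phi(x_\pm))+O(\sqrt n)$. We have shown that
$$\Gamma(\theta_0)\le n\gamma_0+o(n),\qquad\Gamma(\theta)\ge n\gamma_0+n(\theta-\theta_0)x_\pm-C\sqrt n .\tag{11}$$

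*Step 2: There are few cuts.* We may assume $\epsilon<(x_+-x_-)/4$. Fix a large $L\ge\epsilon^{-2}$ and then a small $\delta$. By Lemma 2(ii), this can be done so that the errors in Lemma 3 absorb at most half of the term $c\mathcal G$ in Lemma 1, applied to $u^*$. Lemma 2 and (9) then provide $b>0$, independent of $n$ and $T$, such that the optimal segmentation satisfies
$$\mathcal A(\mu)\ge\mathcal A(\mu^+)+\mathcal A(\mu^-)-\int_D\mathsf s(u)\,dt+3b\Big(\sum_\Lambda\log(1+|\Lambda|)+|D|+\mu(D)\Big)-Cg(T).$$
Let $|\theta-\theta_0|\le b':=\min(\epsilon,b,b/x_+)$. It follows that
$$W(\omega)\le e^{Cng(T)}\,W(\omega^+)W(\omega^-)\,V_De^{-bN(D)}\,e^{n(\gamma_0-3b)|D|}\prod_\Lambda(1+|\Lambda|)^{-3bn}.$$

Fix a segmentation and integrate the right side over all configurations. For fixed $n$ and $\theta$, (3) gives
$$\iint W(\omega^+)W(\omega^-)\,d\omega^+d\omega^-\le e^{\Gamma(\theta)(T-|D|)+o(T)},$$
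uniformly in the segmentation. By (10) and (11), for large $n$ the configurations having this optimal segmentation have total weight at most
$$e^{\Gamma(\theta)T+o(T)}\,e^{-bn|D|}\prod_\Lambda(1+|\Lambda|)^{-3bn}.$$

A segmentation is a word whose letters are deleted blocks and labelled intervals. For large $n$,
$$e^{1-bn}+2e\sum_{r\ge1}(1+r)^{-3bn}\le\tfrac12 .$$
Summing over all words therefore gives
$$\mathbb E\big[e^{\theta N_T+k+|D|}\big]\le e^{\Gamma(\theta)T+o(T)}.\tag{12}$$
The required size of $n$ is uniform over $|\theta-\theta_0|\le b'$.

*Step 3: Ergodic maximizers are nearly pure.* Let $|\theta-\theta_0|\le b'$, and let $Q\in\mathcal M(\theta)$ be ergodic with $m(Q)=nx$. We claim that
$$\min_\pm|x-x_\pm|\le L^{-1/2}\le\epsilon.\tag{13}$$
Suppose instead that $\gamma:=\min_\pm|x-x_\pm|-L^{-1/2}>0$. By Lemma 2(i), every kept interval satisfies $|\mu(\Lambda)-x|\Lambda||\ge\gamma|\Lambda|$.

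By the ergodic theorem, there is a continuous probability density $\psi$, supported in some $[0,r]$, for which $X=n^{-1}\int\psi\,dN$ satisfies $\mathbb E^Q|X-x|<\gamma/4$. Since $|X-x|=X+x-2(X\wedge x)$, this inequality defines an open neighborhood $O$ of $Q$.

Suppose that $R_T\in O$, and put $X_t=X(\vartheta_t\omega^T)$. If a kept interval $\Lambda=[a,a')$ has length at least $r$, then
$$\int_a^{a'-r}X_t\,dt\le\mu(\Lambda)\le\int_{a-r}^{a'}X_t\,dt,\qquad\text{so}\qquad\gamma|\Lambda|\le xr+\int_{a-r}^{a'}|X_t-x|\,dt .$$
These enlarged intervals cover each time at most twice modulo $T$. Summation gives
$$\gamma(T-|D|-rk)\le xrk+\gamma T/2 .$$
Hence $k+|D|$ is at least a fixed positive multiple of $T$ on $\{R_T\in O\}$. Then (4) contradicts (12), which proves (13).

*Step 4: The jump.* Both $\Gamma'(\theta-)$ and $\Gamma'(\theta+)$ are intensities of ergodic maximizers. By (13), for $|\theta-\theta_0|\le b'$ each lies within $\epsilon n$ of $nx_-$ or of $nx_+$. Convexity and (11) give
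$$\Gamma'\big((\theta_0-b')+\big)\le nx_-+o(n),\qquad\Gamma'\big((\theta_0+b')-\big)\ge nx_+-o(n).$$
So for large $n$ the monotone function $\Gamma'$ jumps from the first range to the second at some $\theta_n\in(\theta_0-b',\theta_0+b')$. For $x$ between the two ranges, all minimizers in (2) belong to $\mathcal M(\theta_n)$. By (13), none is ergodic. ∎

### 3.3 Proof of Theorem 1(ii)

The functions $\phi$ and $n\phi(\cdot/n)$ have the same Lipschitz constant. It is thus enough to find a smooth $\phi$ satisfying Assumption 2 with $\phi'<\alpha$.

Start from $\phi_0(x)=\frac\alpha2(2-e^{-x})$. For all but countably many $\theta_0$, the function $\ell(x,\phi_0(x))-\theta_0x$ has a unique minimizer $x_0$. Choose such a $\theta_0$ large enough that $x_0>\sup\phi_0$. Let $U_0$ be this function minus its minimum.

Take a smooth cutoff $0\le\chi\le1$, equal to $1$ on $[-2,2]$ and supported in $[-3,3]$. For small $\eta>0$ and $y=(x-x_0)/\eta$, put
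$$U(x)=(1-\chi(y))U_0(x)+\chi(y)\eta^2(y^2-1)^2 .$$
Then $U\ge0$ has exactly two zeros $x_0\pm\eta$, both nondegenerate, and $\|U-U_0\|_{C^1}=O(\eta)$.

The derivative of $\ell$ in its second argument is nonzero at $(x_0,\phi_0(x_0))$. By the implicit function theorem, the equation
$$\ell(x,\phi(x))=\ell(x,\phi_0(x))+U(x)-U_0(x)$$
has a smooth solution $\phi$ that equals $\phi_0$ for $|x-x_0|\ge3\eta$ and satisfies $\|\phi-\phi_0\|_{C^1}=O(\eta)$. For small $\eta$, the inequalities $0<\phi'<\alpha$ and $x\phi'<\phi$ persist. ∎

## 4 Deterministic Estimates

### 4.1 The Energy Bound

*Proof of Lemma 1.* Put $F(u,v)=\ell(u,\phi(v))-\theta_0u+\gamma_0$. We must bound $\int_0^TF(u_t,v_t)\,dt$, where $v=v^{u\,dt}$.

Let $G_0$ be a primitive of $\log(x/\phi(x))-\theta_0$. Then $G_0''>0$, the derivative $G_0'$ runs from $-\infty$ to $\infty$, and $U'-G_0'=\phi'-x\phi'/\phi$ is bounded. Let $G$ be the convex $C^1$ function that equals $G_0$ on $[a,a']$ and is affine on either side. Choose $a\in(0,x_-)$ small and $a'>x_+$ large. Then $G$ is bounded below, and $\tilde U=U-G_0+G$ decreases on $[0,a]$ and increases on $[a',\infty)$.

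Integrating $\partial_uF$ from $v$ to $u$ gives
$$F(u,v)-G(u)+G(v)=\tilde U(v)+(G_0-G)(u)+\int_v^u\log\frac{\phi(y)}{\phi(v)}\,dy .$$
All three terms on the right are nonnegative. Write $d(u)=\min_\pm|u-x_\pm|$. The second term is at least $cu\log u$ for large $u$, and the first is at least $c$ for large $v$. On a bounded square, the first is at least $cd(v)^2$ and the third is at least $c(u-v)^2$. Therefore
$$F(u,v)-G(u)+G(v)\ge c\rho(d(u))+c(\pi u-\pi v)^2,$$
where $\pi$ is the projection onto $[x_-,x_+]$.

Set $u_s=0$ for $s<0$. Since $G$ is convex and $G''\ge c$ on $[x_-,x_+]$,
$$\int_{-\infty}^th(t-s)G(u_s)\,ds-G(v_t)\ge c\int_{-\infty}^th(t-s)(\pi u_s-\pi v_t)^2ds .$$
Furthermore,
$$\int_0^T\Big(G(u_t)-\int_{-\infty}^th(t-s)G(u_s)\,ds\Big)dt=\int_0^TG(u_s)\bar h(T-s)\,ds-G(0)g(T)\ge-Cg(T).$$
Add these three bounds, and use
$$1_{\xi_s\ne\xi_t}\le C\big[(\pi u_s-\pi u_t)^2+\rho(d(u_s))+\rho(d(u_t))\big].$$
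We obtain
$$\int_0^TF(u_t,v_t)\,dt\ge c\int_0^T\rho(d(u_t))\,dt+c\iint_{0<s<t<T}h(t-s)1_{\xi_s\ne\xi_t}\,ds\,dt-Cg(T).$$

Pairs within one block contribute at least $\frac12h(1)|\{\xi\ne\sigma\}|$ to the double integral. After reducing $c$, we may therefore replace $\xi$ by $\sigma$ and $d(u)$ by $u-\sigma$.

Let $\Delta(d)$ count the pairs of blocks at distance $d$ with different phases. The double integral is now at least $\sum_dh(d+1)\Delta(d)$. Since $\Delta(d)\le d\Delta(1)$,
$$\mathcal E(\sigma)-\sum_dh(d+1)\Delta(d)\le\Delta(1)\sum_dd\,\big(h(d-1)-h(d+1)\big)\le Ch(2)\Delta(1).$$
Thus the double integral is at least $c\,\mathcal E(\sigma)$. ∎

### 4.2 The Entropy Bound

The next lemma turns the condition $\kappa(h)>0$ into a bound on the number of phase changes at all scales.

**Lemma 4.** *Let $(J_d)_{d\ge1}$ be nonnegative, nonincreasing and summable. Suppose that $g_J(r):=\sum_d(d\wedge r)J_d\ge c\log(1+r)$ for all integers $r\ge1$. For a two-valued sequence $\sigma_0,\dots,\sigma_{T-1}$, let $\mathsf b(r)$ be the largest number of disjoint intervals that each contain at least $r$ sites of each value. Then, with $C$ depending only on $(J_d)$,*
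$$\sum_{j\ge0}\mathsf b(2^j)\le C\Big(\sum_{j<i}J_{i-j}1_{\sigma_i\ne\sigma_j}+g_J(T)\Big).$$

*Proof.* Extend $\sigma$ to $\mathbb Z$ by one constant value, which adds at most $2g_J(T)$ to the sum on the right. Let
$$\Delta(d)=\#\{i\in\mathbb Z:\sigma_i\ne\sigma_{i+d}\},\qquad\Delta^*(r)=\max_{0\le d\le r}\Delta(d).$$
Both functions are bounded and subadditive. For $1\le d\le r$, average the inequality $\Delta(d)\le\Delta(e)+\Delta(|d-e|)$ over $1\le e\le r$. This gives
$$\sum_{d=1}^r\Delta^*(d)\le r\Delta^*(r)\le3\sum_{d=1}^r\Delta(d).$$
As $J_d$ is nonincreasing, it follows that $\sum_dJ_d\Delta^*(d)\le3\sum_dJ_d\Delta(d)$.

Since $\Delta^*(d)\le(1+d/r)\Delta^*(r)$, the least concave majorant of $\Delta^*$ is at most $2\Delta^*$. It is bounded and vanishes at $0$, so it has the form $d\mapsto\sum_{r\ge1}a_r(d\wedge r)$ with $a_r\ge0$. Hence
$$\sum_dJ_d\Delta(d)\ge\frac16\sum_ra_rg_J(r)\ge c\sum_ra_r\log(1+r)\ge c\sum_{j\ge0}2^{-j}\Delta^*(2^j).$$

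It remains to show that $\mathsf b(r)\le C\Delta^*(r)/r$. Split an interval counted by $\mathsf b(r)$ into subintervals with lengths in $[r,2r]$. If two adjacent subintervals have different majority values, they contain at least $r^2/4$ discordant pairs at distance at most $4r$. Otherwise all majorities agree, and each of at least $r$ minority sites has at least $r/2$ discordant partners in its own subinterval. Thus
$$\tfrac14r^2\,\mathsf b(r)\le\sum_{d\le4r}\Delta(d)\le16r\Delta^*(r).\qquad∎$$

*Proof of Lemma 2.* (i) Deleting $\Lambda'$ does not increase the terms $p(\cdot)$ in (8), and it cannot lower the total. This proves the inequality.

Next let two kept intervals have the same label $x$ and lengths at least $r$. Let $E$ be the set of blocks between them. Merge the two intervals and $E$ into one kept interval with label $x$. The function $p$ is concave and positive, and $p'\le1/L$. So the terms $p(\cdot)$ and $|D|/L$ together fall by at least $2p(r)-p(2r)\ge p(r)/2$.

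The quadratic terms change only on deleted blocks and on kept intervals of the other label. There we use $w_i(x)^2\le2w_i^2+C1_{\sigma_i\ne x}$ and the inequality just proved. Optimality gives a constant $c_0\in(0,1]$ with
$$\sum_{i\in E\cap D}w_i^2+\#\{i\in E:\sigma_i\ne x\}\ge c_0\,p(r).\tag{14}$$
In particular $E$ is not empty, which completes (i).

(ii) By (14), between two consecutive kept intervals either $\sigma$ changes or the deleted blocks have $\sum w_i^2\ge c_0$. By (9), $k\le C(\mathcal G+1)$.

If $\sigma$ is constant on $8L$ consecutive deleted blocks, we could keep them as a new interval. Optimality then gives $\sum w_i^2\ge8-p(8L)=5$ on these blocks. So $D$ contains at most $C\mathcal G$ disjoint runs of length $8L$. Since $D$ has at most $k+1$ components, (ii) follows.

(iii) Let $k_j$ be the number of kept intervals of length at least $r_j=c_0^{-2}4^{j+1}L$, and consider two consecutive ones. By (14), at least one of the following holds:

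- the stretch from the first to the second, inclusive, has at least $2^j$ blocks of each phase;
- the deleted blocks between them have $\sum w_i^2\ge2^j$, and hence $\sum(w_i\wedge w_i^2)\ge2^{j/2-1}$.

Alternate stretches are disjoint, so $k_j\le1+2\mathsf b(2^j)+C2^{-j/2}\mathcal G$. Also $k_j=0$ when $r_j>T$. By (7) and $\kappa(h)>0$, Lemma 4 applies to $J_d=h_d$, and $\log(1+T)\le Cg(T)$. Thus
$$\sum_\Lambda\log(1+|\Lambda|)\le C_L\Big(k+\sum_jk_j\Big)\le C_L(\mathcal G+g(T)).\qquad∎$$

### 4.3 The Error of the Rearrangement

For $i\in K$ put $\bar w_i=w_i+L^{-1/2}$. Let $\psi_i\ge0$ be monotone on each kept interval. Lemma 2(i), summation by parts and the Cauchy–Schwarz inequality give
$$\sum_K\psi_i\bar w_i^2\le\frac CL\sum_K\psi_i,\qquad\sum_K\psi_i\bar w_i\le\frac C{\sqrt L}\sum_K\psi_i .\tag{15}$$
Below, $\operatorname{Var}$ denotes total variation on the block under consideration. We extend $\phi$ to a $C^2$ function on $\mathbb R$, bounded above and away from zero, with bounded first and second derivatives.

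*Proof of Lemma 3(i).* Let $\zeta_j=\int_{B_j}u1_{u>\delta^{-1/2}}\,dt$ and $\zeta=\sum_D\zeta_j$. Then $\zeta\le C\mathcal G/\log(1/\delta)$. The measure $\mu-\tilde\mu$ has mass zero in each cell, so for $j\in D$,
$$\Big|\int_{B_j}f\,d(\mu-\tilde\mu)\Big|\le2\zeta_j\sup|f|+\sqrt\delta\operatorname{Var}f .\tag{16}$$
Also $\int_0^T|v^\mu-v^{\tilde\mu}|\,dt\le2h(0)\delta\mu(D)$. Write
$$\mathcal A(\mu)-\mathcal A(\tilde\mu)=\int\big(\phi(v^\mu)-\phi(v^{\tilde\mu})\big)dt-\int\log\frac{\phi(v^\mu)}{\phi(v^{\tilde\mu})}\,d\tilde\mu-\int\log\phi(v^\mu)\,d(\mu-\tilde\mu).$$
We bound the three integrals in absolute value.

The first is at most $C\delta\mu(D)$. On $D$, the second is at most $C\zeta+C\sqrt\delta\mu(D)$, as one sees by splitting at $u=\delta^{-1/2}$. On $K$, by (16) and (15), it is at most
$$C\sum_{j\in D}(\zeta_j+\sqrt\delta)\sum_{i\in K,\,i>j}h_{i-j}(1+w_i)\le C(\zeta+\sqrt\delta|D|).$$
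For the third, note that $\operatorname{Var}_{B_i}v^\mu\le2\sum_{j\le i}h_{i-j}\mu(B_j)$. By (15), the sum of this over $i\in D$ is at most $C(|D|+\mu(D))$. So (16) bounds the third integral by $C\zeta+C\sqrt\delta(|D|+\mu(D))$. Now apply (9). ∎

*Proof of Lemma 3(ii).* Let $\nu=(\mu-\sigma_t\,dt)1_K$, so that $\tilde\mu=u^*dt+\nu$. Comparing averages cell by cell gives, for $j\in K$,
$$\Big|\int_{B_j}f\,d\nu\Big|\le w_j\sup|f|+x_+\delta\operatorname{Var}f .\tag{17}$$
For $t\in K$, let $K(t)$ be the set $K_\pm$ containing $t$, and let $\hat t$ be the position of $t$ after its intervals are joined. We use the same notation for blocks. Define
$$y_t=v_t^{u^*dt}-\sigma_t,\qquad z_t=\int_{s<t}h(t-s)\,\nu(ds),\qquad\hat z_t=\int_{s\in K(t),\,s<t}h(\hat t-\hat s)\,\nu(ds).$$

*Step 1: Perimeters.* For $i\in K$, put
$$P_i=\sum_{j<i,\ j\notin K(i)}h_{i-j},\qquad P_i^*=\sum_{j>i,\ j\notin K(i)}h_{j-i},\qquad\mathcal P=\sum_K(P_i+P_i^*),$$
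where $j$ ranges over $\mathbb Z$. On each kept interval, $P_i$ is nonincreasing and $P_i^*$ is nondecreasing. By (7),
$$\mathcal P\le2\mathcal E(\sigma)+C\sum_Eg(|E|)+Cg(T),$$
where $E$ runs over the components of $D$. Since $g(r)\le g(L)(1+r/L)$, Lemma 2(ii) gives
$$\mathcal P\le Cg(L)(\mathcal G+g(T)).\tag{18}$$

*Step 2: Bounds on $y,z,\hat z$.* On $B_i$ we have $|y|\le CY_i$, where
$$Y_i=\bar h(i)+\sum_{0\le j\le i}h_{i-j}\big(w_j1_{j\in D}+1_{\sigma_j\ne\sigma_i}\big).$$
On each kept interval, $Y_i$ is nonincreasing and $\operatorname{Var}_{B_i}y\le CY_i$.

For $i\in D$, (17) and (15) give $|z|\le CL^{-1/2}e_i$ on $B_i$, where $e_i=\sum_{j\in K,\,j<i}h_{i-j}$. Here $e_i\le C$ and $\sum_De_i\le\mathcal P$.

For $i\in K$, (17) gives $|z|+|\hat z|+\bar w_i\le CX_i$ on $B_i$, where
$$X_i=\sum_{j\in K,\,j\le i}h_{i-j}\bar w_j+\sum_{j\in K(i),\,j\le i}h_{\hat\imath-\hat\jmath}\,\bar w_j .$$
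Earlier kept intervals contribute at most $CL^{-1/2}$ to $X_i$, by (15). The interval containing $i$ contributes a one-sided convolution with a summable kernel. By Young's inequality and Lemma 2(i), $\sum_{\Lambda'}X_i^2\le C|\Lambda'|/L$ on every initial segment $\Lambda'$. Hence (15) holds with $X_i$ in place of $\bar w_i$ whenever $\psi$ is nonincreasing on each kept interval.

To compare $z$ with $\hat z$, let $j<i$ lie in different kept intervals, and put
$$q_{ij}=\begin{cases}h_{i-j},&\sigma_i\ne\sigma_j,\\ h(\hat\imath-\hat\jmath-1)-h(i-j+1),&\sigma_i=\sigma_j.\end{cases}$$
Set $q_{ij}=0$ for all other pairs. By monotonicity of $h$, the kernel representing $z-\hat z$ on $B_i\times B_j$ is bounded by $q_{ij}$, and its variation in either variable is at most $2q_{ij}$. Thus $|z-\hat z|\le C\sum_jq_{ij}\bar w_j$ on $B_i$.

We claim that
$$\sum_jq_{ij}\le4P_i,\qquad\sum_iq_{ij}\le4P_j^*.\tag{19}$$
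Let $r$ be the number of blocks preceding $i$ in its own interval. Over the earlier intervals of the same label,
$$\sum_jh(\hat\imath-\hat\jmath-1)\le\sum_{d\ge r}h(d),\qquad\sum_jh(i-j+1)\ge\sum_{d\ge r+2}h(d)-P_i .$$
The block just before the interval of $i$ is not in $K(i)$, so $h(r)\le P_i$. The same label therefore contributes at most $3P_i$ to $\sum_jq_{ij}$, and the other label at most $P_i$. The second inequality in (19) is symmetric.

Put $S_i=Y_i+\sum_jq_{ij}\bar w_j$. Using $2\bar w_jX_i\le\bar w_j^2+X_i^2$, together with (19) and (15), we obtain
$$\sum_KS_iX_i\le\frac C{\sqrt L}\sum_KY_i+\frac{C\mathcal P}L .\tag{20}$$

*Step 3: Expansion.* Let $f_x(v)=\phi(v)-x\log\phi(v)$. Since $U(x_\pm)=0$, we have $\mathsf s(\sigma)=-f_\sigma(\sigma)$.

For $t\in K_\pm$, the memory $v^{\mu^\pm}_{\hat t}$ equals $\sigma_t+\hat z_t-\sigma_t\bar h(\hat t)$. By (15), dropping the last term changes $\mathcal A(\mu^\pm)$ by at most $Cg(T)$. Up to this error, the expression in Lemma 3(ii) is
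$$\begin{aligned}&\int_D\big[f_u(\sigma+y+z)-f_u(\sigma+y)\big]dt\\&\quad+\int_K\big[f_\sigma(\sigma+y+z)-f_\sigma(\sigma+y)-f_\sigma(\sigma+\hat z)+f_\sigma(\sigma)\big]dt-\int_K\chi\,d\nu,\end{aligned}\tag{21}$$
where $\chi=\log\phi(\sigma+y+z)-\log\phi(\sigma+\hat z)$.

Let $a_t=f'_{\sigma_t}(\sigma_t)$. By Taylor's theorem, the first integrand differs from $a_tz_t$ by at most $C|z|(|u-\sigma|+|y|+|z|)$. Since $w_i\le CY_i$ on $D$, these errors sum to at most
$$\frac C{\sqrt L}\sum_De_iY_i+\frac{C\mathcal P}L .\tag{22}$$
The second integrand differs from $a_t(z_t-\hat z_t)$ by at most
$$C|y||z|+C|z-\hat z|(|z|+|\hat z|)\le CS_iX_i .$$

For the third integral, note that $|\nu|(B_j)\le C(1+w_j)$. On a kept block $B_i$ we therefore have
$$|y+z-\hat z|\le CS_i,\qquad\operatorname{Var}(y+z-\hat z)\le C(S_i+P_i),\qquad\operatorname{Var}\hat z\le C(1+X_i).$$
As $\log\phi$ has two bounded derivatives, $|\chi|\le CS_i$ and $\operatorname{Var}\chi\le C(P_i+S_i+S_iX_i)$. By (17) and $\delta\le1/L$,
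$$\Big|\int_{B_i}\chi\,d\nu\Big|\le C(S_iX_i+P_i/L).$$

The remaining linear terms are $\int_0^Ta_tz_t\,dt-\int_Ka_t\hat z_t\,dt=\int_K\beta\,d\nu$, where
$$\beta(s)=\int_s^Th(t-s)(a_t-a_s)\,dt+a_s\bar h(|K(s)|-\hat s)-a_s\bar h(T-s).$$
On $B_j$, each of these three terms is monotone and is bounded in absolute value by
$$C\sum_{j<i<T}h_{i-j}1_{\sigma_i\ne\sigma_j}+C\bar h(|K(j)|-\hat\jmath-1).$$
This bound is nondecreasing on each kept interval. By (17) and (15),
$$\Big|\int_K\beta\,d\nu\Big|\le\frac C{\sqrt L}\big(\mathcal E(\sigma)+g(T)\big).\tag{23}$$

*Step 4: Summation.* Set $e_i=1$ for $i\in K$. For $j\in D$, let $e_j^*=\sum_{j\le i<T}h_{i-j}e_i$. Then $e_j^*\le C$ and $\sum_De^*_j\le C\mathcal P$. Splitting at $w_j=1$, and using (9) and the Cauchy–Schwarz inequality, we find
$$\sum_ie_iY_i\le\sum_De^*_jw_j+C\big(\mathcal E(\sigma)+g(T)\big)\le C\big(\sqrt{\mathcal P\mathcal G}+\mathcal G+g(T)\big).$$
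By (20), (22) and (23), the absolute value of (21) is at most
$$\frac C{\sqrt L}\big(\sqrt{\mathcal P\mathcal G}+\mathcal G+g(T)\big)+\frac{C\mathcal P}L .$$
The lemma follows from (18), since $g(1)\le g(L)\le L$. ∎

## 5 An Application to the Ising Chain

*Proof of Theorem 3.* Use $\mathcal E$ and $g$ with $J_d$ in place of $h_d$ and $g_J$ in place of $g$. With free boundary conditions on $\{0,\dots,T-1\}$, a configuration $S$ has weight $e^{-2\beta\mathcal E(S)}$ at inverse temperature $\beta$. Under this measure, the empirical field lies in any given neighborhood of a translation-invariant Gibbs state with probability $e^{-o(T)}$; see Georgii [12, Chapter 15]. This is the analogue of (4).

Suppose the spontaneous magnetization is positive. Then the plus and minus states are distinct ergodic Gibbs states, and the interleaving argument of Section 2 applies. The conditions on point counts are no longer needed. Inequality (6) is immediate, because the interaction between different pieces is at most $C\sum_\Lambda g(|\Lambda|)$. Hence $\liminf g(L)/\log L>0$.

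Conversely, suppose this lower limit is positive. Given $S$, choose $\sigma\in\{-1,1\}^T$ to minimize
$$\#\{i:\sigma_i\ne S_i\}+\frac18\sum_\Lambda\sqrt{|\Lambda|},$$
where $\Lambda$ runs over the $k$ maximal intervals on which $\sigma$ is constant. Call $i$ an *error* if $\sigma_i\ne S_i$.

Replacing $\sigma$ by $S$ on an initial or final segment $\Lambda'$ of such an interval raises the second term by at most $|\Lambda'|/8$. So at most one eighth of the sites of $\Lambda'$ are errors. Since $J_d$ is nonincreasing, summation by parts gives, for the pointwise product $S\sigma$,
$$\mathcal E(S)-\mathcal E(S\sigma)\ge\sum_{j<i,\ \sigma_i\ne\sigma_j}J_{i-j}\big(1-2\cdot1_{S_i\ne\sigma_i}-2\cdot1_{S_j\ne\sigma_j}\big)\ge\tfrac12\mathcal E(\sigma).$$
For fixed $\sigma$ the map $S\mapsto S\sigma$ is injective. Hence $\sigma$ is selected with probability at most $e^{-\beta\mathcal E(\sigma)}$.

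Take two intervals of the same sign and of length at least $4^{j+4}$. Merging them with everything between them lowers the second term by at least $2^j$. So at least $2^j$ sites of the opposite sign lie between them. Also $k\le1+\mathcal E(\sigma)/J_1$. As in Lemma 2(iii), Lemma 4 now gives
$$\sum_\Lambda\log(1+|\Lambda|)\le C(\mathcal E(\sigma)+g(T)).$$
For large $\beta$, summing over words as in (12) yields $\mathbb Ee^k\le e^{o(T)}$.

On each interval $\Lambda$, the average spin has absolute value at least $3/4$. Step 3 of Section 3.2, applied to the nonnegative variables $1+S_i$, shows that every ergodic Gibbs state has magnetization at least $3/4$ in absolute value. The spontaneous magnetization is therefore positive. ∎

## 6 Concluding Remarks

The quantity $g(L)$ is the order of the cost of a change of phase that persists for time $L$, and $\log L$ is the entropy of its position. Theorem 1 shows that comparing these two quantities decides whether an exciting function permits a phase transition.

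Two questions remain. For a fixed rate function of moderate intensity and $\kappa(h)>0$, our results do not decide whether a transition occurs. Also, monotonicity of $h$ is used in Lemma 4 and throughout Section 4.3, and we do not know the correct criterion for nonmonotone or signed exciting functions.

## Bibliography

[1] Aizenman, M., Chayes, J. T., Chayes, L. and C. M. Newman. (1988). Discontinuity of the magnetization in one-dimensional $1/|x-y|^2$ Ising and Potts models. *J. Stat. Phys.* **50**, 1–40.

[2] Berbee, H. (1989). Uniqueness of Gibbs measures and absorption probabilities. *Ann. Probab.* **17**, 1416–1431.

[3] Bordenave, C. and G. L. Torrisi. (2007). Large deviations of Poisson cluster processes. *Stochastic Models* **23**, 593–625.

[4] Brémaud, P. and L. Massoulié. (1996). Stability of nonlinear Hawkes processes. *Ann. Probab.* **24**, 1563–1588.

[5] Cheng, Z. and H. Wang. (2026). Limit theorems for discrete-time nonlinear marked Hawkes processes. arXiv:2612.27772.

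[6] Dembo, A. and O. Zeitouni. *Large Deviations Techniques and Applications*, 2nd edition. Springer, 1998.

[7] Duminil-Copin, H., Garban, C. and V. Tassion. (2024). Long-range models in 1D revisited. *Ann. Inst. H. Poincaré Probab. Statist.* **60**, 232–241.

[8] Dyson, F. J. (1969). Existence of a phase-transition in a one-dimensional Ising ferromagnet. *Comm. Math. Phys.* **12**, 91–107.

[9] Dyson, F. J. (1969). Non-existence of spontaneous magnetization in a one-dimensional Ising ferromagnet. *Comm. Math. Phys.* **12**, 212–215.

[10] Fröhlich, J. and T. Spencer. (1982). The phase transition in the one-dimensional Ising model with $1/r^2$ interaction energy. *Comm. Math. Phys.* **84**, 87–101.

[11] Gao, F. and L. Zhu. (2018). Some asymptotic results for nonlinear Hawkes processes. *Stochastic Process. Appl.* **128**, 4051–4077.

[12] Georgii, H.-O. *Gibbs Measures and Phase Transitions*, 2nd edition. De Gruyter, 2011.

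[13] Hawkes, A. G. (1971). Spectra of some self-exciting and mutually exciting point processes. *Biometrika* **58**, 83–90.

[14] Johansson, K. (1991). Condensation of a one-dimensional lattice gas. *Comm. Math. Phys.* **141**, 41–61; and (1995). On separation of phases in one-dimensional gases. *Comm. Math. Phys.* **169**, 521–561.

[15] Kac, M. and C. J. Thompson. (1969). Critical behavior of several lattice models with long-range interaction. *J. Math. Phys.* **10**, 1373–1386.

[16] Rogers, J. B. and C. J. Thompson. (1981). Absence of long-range order in one-dimensional spin systems. *J. Stat. Phys.* **25**, 669–678.

[17] Ruelle, D. (1968). Statistical mechanics of a one-dimensional lattice gas. *Comm. Math. Phys.* **9**, 267–278.

[18] Simon, B. and A. D. Sokal. (1981). Rigorous entropy-energy arguments. *J. Stat. Phys.* **25**, 679–694.

[19] Thouless, D. J. (1969). Long-range order in one-dimensional Ising systems. *Phys. Rev.* **187**, 732–733.

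[20] Wang, Y. and L. Zhu. (2026). Moderate deviations for nonlinear Hawkes processes. arXiv:2609.10203.

[21] Zhu, L. *Nonlinear Hawkes Processes*. PhD thesis, New York University, 2013. arXiv:1304.7531.

[22] Zhu, L. (2014). Process-level large deviations for nonlinear Hawkes point processes. *Ann. Inst. H. Poincaré Probab. Statist.* **50**, 845–871.

[23] Zhu, L. (2015). Large deviations for Markovian nonlinear Hawkes processes. *Ann. Appl. Probab.* **25**, 548–581.
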